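# Isomorphism of transitive codes and permutation groups in quasipolynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic quasipolynomial algorithms for two isomorphism problems whose best known general algorithms are exponential. The first is equivalence of linear codes given with transitive automorphism groups, which include all group codes. The second is conjugacy of transitive permutation groups. More generally, conjugacy of groups of degree $n$ with $r$ orbits can be decided in time $2^{O(r)}n^{O(\log n)}$.

## 1. Introduction

### Previous results

*Code equivalence* asks whether two linear codes in $\mathbb F_q^N$ differ by a permutation of the coordinates, or by a monomial map. For fixed $q$, the best worst-case bounds are $2^{N+o(N)}$ deterministically and $2^{N/2+o(N)}$ with randomness, due to Babai [BCGQ] and Bennett et al. [Be]. See [HMSW] for a recent survey.

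Some special cases are easier. Permutation equivalence of codes with trivial hull reduces to graph isomorphism [BOS]. Muzychuk [Mu] related semisimple group codes to Cayley digraphs and solved the semisimple cyclic case. Muzychuk and Ponomarenko [MP] reduced isomorphism of objects invariant under a regular *cyclic* group to a search in a solvable group. We know of no subexponential bound for codes invariant under an arbitrary regular or transitive group.

*Permutational isomorphism* asks whether two subgroups of $\mathrm{Sym}(n)$, given by generators, are conjugate. Babai, Codenotti and Qiao [BCQ] solved it for transitive groups $G$ in time $2^{O(n)}|G|^{O(1)}$. The best known bound, even for transitive groups, is Wiebking's $2^{O(n)}$ [Wi].

For the related normaliser problem, Roney-Dougal and Siccha [RS] obtained $2^{O(\log^3n)}$ for primitive groups. Chang and Roney-Dougal [CR] obtained quasipolynomial bounds when the normaliser is primitive or $|G|<n^{1+\lfloor\log n\rfloor}$. Luks and Miyazaki [LM] gave a polynomial algorithm inside ambient groups with bounded nonabelian composition factors.

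### New results

**Theorem A.** *Let two linear codes in $\mathbb F_q^N$ be given, each with generators for a group of automorphisms having at most $r$ orbits on the coordinates. One can decide whether they are equivalent, and find an equivalence, in time $(Nq)^{O(r\log^2(Nq))}$. This holds for both permutation and monomial equivalence.*

The two groups need not be isomorphic, and the equivalence need not respect them. For $q\le N^{O(1)}$, the bound is quasipolynomial for all group codes (left ideals of group algebras) and for quasi-cyclic codes of polylogarithmic index. It is subexponential whenever $r=o(N/\log^3N)$. The groups must be supplied, and we do not improve the bound for codes without symmetry.

**Theorem B.** *Given $G,G'\le\mathrm{Sym}(n)$ with at most $r$ orbits, the coset of all permutations conjugating $G$ to $G'$ can be computed in time $2^{O(r)}n^{O(\log n)}$. In particular, conjugacy and normalisers of transitive groups can be computed in time $n^{O(\log n)}$.*

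Both factors meet known barriers.

- Regular groups are conjugate exactly when they are isomorphic. So $n^{o(\log n)}$ for $r=1$ would give the same bound for isomorphism of Cayley tables, which is open [Su].
- A binary code of length $r$ with full support is a group of degree $2r$ with $r$ orbits. So replacing $2^{O(r)}$ by $2^{o(r)}$ would make binary code equivalence subexponential.

Theorem A follows from a statement about arbitrary objects. Call a group *tame* if it has no section $\mathrm{Alt}(k)$ with $k>d:=\lceil c\log n\rceil$. The absolute constant $c$ is fixed in Section 2.

**Theorem C.** *Given $G,G'\le\mathrm{Sym}(n)$ with at most $r$ orbits each, one can construct in time $n^{O(r\log^2n)}$ a list of cosets of tame groups with the following property. Let $\mathrm{Sym}(n)$ act on any set, and let $X$ and $Y$ be elements fixed by $G$ and $G'$ respectively. If some permutation maps $X$ to $Y$, then a permutation in one of the listed cosets does.*

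### Method

The key idea comes from [RS]. A primitive group is either small or has an explicit large alternating socle. In the small case one enumerates the images of logarithmically many generators, and these determine a conjugating permutation. In the large case one works in the normaliser of the socle.

We apply this idea at every node of a tree of block systems. For Theorem C we apply it to the primitive sections of the *unknown* group $\mathrm{Aut}(X)$, using the known subgroup $G$ to limit the enumeration. The large alternating groups are never searched, because they can be absorbed into automorphisms.

All algorithms are deterministic. The proofs use the classification of finite simple groups.

## 2. Preliminaries

Logarithms are to base 2, maps act on the right, and $n$ is assumed large. Generating sets have polynomial size. We write $G_\Delta$ for a setwise stabiliser, $G_{(\Delta)}$ for a pointwise stabiliser and $G^\Delta$ for an induced group. The normaliser of $S$ in the symmetric group on its domain is $N(S)$.

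A *coset* is either empty or a set $H\sigma$, where $H\le\mathrm{Sym}(\Omega)$ and $\sigma:\Omega\to\Omega'$ is a bijection. The bijections $x$ with $G^x=G'$ form a coset $\mathrm{Iso}(G,G')$.

We use the standard polynomial-time algorithms for orbits, blocks, kernels, pointwise stabilisers, socles and their simple factors [Se, KL]. A coset presented as a union of listed cosets can be computed from the list. Sylow subgroups, their normalisers, and elements conjugating one to another can also be found in polynomial time [Ka].

The following principle is the core of [RS, Theorem 3.3].

**(E)** A bijection $\lambda:B\to B'$ is determined by the conjugates $u_1^\lambda,\dots,u_t^\lambda$ of given permutations of $B$, together with the image of one point from each orbit of $\langle u_1,\dots,u_t\rangle$. From these data it can be reconstructed, or shown not to exist, in polynomial time.

**Lemma 1.** *If a group has $s$ orbits on a set of size $m\ge2$, its invariant equivalence relations can be listed in time $m^{O(s\log m)}$.*

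*Proof.* Sum $1+\log|O|$ over the orbits $O$ on the set of classes. A proper invariant coarsening merges two orbits or at least halves one, so it lowers this sum by at least 1. Hence every invariant equivalence relation is generated, as such, by at most $s(1+\log m)$ pairs. Try all choices. ∎

### Tame groups

Tameness is preserved by subgroups, quotients and extensions.

If $\mathrm{Alt}(k)$ is a section of $\mathrm{GL}(e,q)$, then $\lfloor k/4\rfloor\le2e$. To see this, choose $p\in\{2,3\}$ not dividing $q$. Every $p$-subgroup of $\mathrm{GL}(e,q)$ is monomial over the algebraic closure, and so is generated by $2e$ elements. But $\mathrm{Alt}(k)$ contains an elementary abelian $p$-group of rank $\lfloor k/4\rfloor$.

Call a simple group *light* if it is cyclic, alternating of degree at most $d$, or non-alternating of order at most $n^{1+\log n}$. By the order formulae, a group of Lie type of this last kind is a section of some $\mathrm{GL}(e,q)$ with $e=O(\log n)$. We can therefore fix $c\ge10$ so that all light groups, and all $\mathrm{GL}(e,q)$ with $e\le\log n$, are tame.

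Groups of order at most $n$ are tame. So is the normaliser of a Sylow 2-subgroup in any finite group, since it is an extension of a 2-group by a group of odd order.

### Primitive groups

For $k\ge5$ and $1\le j<k/2$, let $A(k,j,\ell)$ be $\mathrm{Alt}(k)^\ell$ acting on $\ell$-tuples of $j$-subsets of $[k]$. Its normaliser is $\mathrm{Sym}(k)\wr\mathrm{Sym}(\ell)$ [CR, Lemma 3.3]. We use three further published facts.

**(F1)** [Ma] A primitive group of degree $m$ has socle $A(k,j,\ell)$, or is one of four Mathieu groups, or has order less than $m^{1+\lfloor\log m\rfloor}$.

In the first case its order is at most $(k!)^\ell\ell!\le m^{k+\log m}$. So there is $b=O(\log n)$ such that a primitive group of degree $m\le n$ has order at most $m^b$, unless its socle is $A(k,j,\ell)$ with $k>d$. In particular, this bound holds for tame primitive groups.

**(F2)** (O'Nan–Scott; see [DM, Chapter 4].) The socle $S$ of a primitive group of degree $m$ is isomorphic to $T^\ell$, with $T$ simple and $\ell\le\log m$. One of the following holds:

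1. $S$ is abelian and regular.
2. $|T|\le m$, and a point stabiliser of $S$ is isomorphic to $T^{\ell'}$ with $0\le\ell'<\ell$.
3. $S$ acts coordinatewise on a power $\Delta^\ell$, where $T$ is the socle of an almost simple primitive group on $\Delta$.

Simple groups are 2-generated, and in case 3 a point stabiliser of $T$ is 4-generated [BLS, Theorem 2]. So a point stabiliser of $S$ is always generated by $4\ell$ elements.

**(F3)** (A consequence of [DM, Theorem 5.2A].) Let $k>d$, let $U\le\mathrm{Alt}(k)$ have index at most $n$, and let $D$ be its largest orbit. Then $k-|D|\le\log n$ and $\mathrm{Alt}(D)\le U$.

Let $S$ be transitive of degree $m$, with $2\le m\le n$. Call $S$ *small* if $S\cong T^\ell$ with $T$ light, $\ell\le\log m$ and $|S|\le m^b$. Call $S$ *large* if it is permutation isomorphic to some $A(k,j,\ell)$ with $k>d$.

**Lemma 2.**

(a) *The socle of a primitive group of degree $2\le m\le n$ is small or large.*

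(b) *If $S$ is small, then $N(S)$ is tame and has order $m^{O(\log n)}$.*

(c) *If $S$ is large, then $N(S)/S$ is tame. Every nontrivial normal subgroup of a primitive group with socle $S$ contains $S$.*

(d) *If each of $S,S'$ is small or large, then $\mathrm{Iso}(S,S')$ can be computed in time $n^{O(\log n)}$.*

(e) *Every non-tame composition factor of a subgroup of $\mathrm{Sym}(n)$ is alternating.*

*Proof.* (a) Unless $T=\mathrm{Alt}(k)$ with $k>d$, the socle is small by (F1) and (F2). In the remaining case $|T|>n$, so case 3 of (F2) holds. Apply (F3) to a point stabiliser $T_\delta$ to obtain $D\subsetneq[k]$. The stabiliser of $\delta$ in the almost simple group normalises $T_\delta$, so it preserves $D$. By maximality it is the full stabiliser of $D$. Thus $T$ acts on subsets of size $k-|D|$, and the socle is large.

(b), (d) Let $S$ be small. If $S$ is abelian, an isomorphism to $S'$ is determined by the images of a basis, giving at most $m^\ell$ choices. Otherwise it is determined by a matching of the simple factors and the images of two generators of each, giving at most $\ell!\,|S|^2$ choices. With (E), this gives the algorithm and the order bound.

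The centraliser of $S$ is semiregular, so it has order at most $m$. The quotient of $N(S)$ by it embeds in $\mathrm{GL}(\ell,p)$ or in $\mathrm{Aut}(T)\wr\mathrm{Sym}(\ell)$. Both are tame, as $\mathrm{Out}(T)$ is solvable.

For large $S$, a permutation isomorphism to $A(k,j,\ell)$ can be found in polynomial time ([RS, Lemma 4.3], [CR, Lemma 3.4]). The normaliser of that group is known, so (d) follows.

(c) The quotient is $C_2\wr\mathrm{Sym}(\ell)$. A minimal normal subgroup of the primitive group is a transitive normal subgroup of $S$, and hence equals $S$.

(e) By induction on orbits and block systems, every composition factor is a composition factor of a primitive group of degree at most $n$. Apply (a)–(c). ∎

## 3. Conjugacy inside a tame coset

Let $|\Omega|\le n$, and fix a partition of $\Omega$ into at most $r$ parts. Call $H\le\mathrm{Sym}(\Omega)$, and its cosets, *$r$-tame* if $H$ permutes the parts and the stabiliser of each part induces a tame group on that part. Subgroups inherit this property. Tame groups are 1-tame.

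We use Luks's recursion [Lu] in the following form. An instance of a *window problem* consists of a coset $C=H\sigma$, an $H$-invariant *window* $\Phi\subseteq\Omega$, and further data. Here $H$ acts on $\Omega$, possibly unfaithfully, as an $r$-tame group. The answer is a subcoset of $C$. We require:

- **(R1)** If $C$ is split into cosets of a subgroup, the answer is the union of the answers for those cosets.
- **(R2)** If $\Phi$ is the disjoint union of invariant sets $\Phi_1$ and $\Phi_2$, the instance reduces in polynomial time to two successive instances on subcosets, one with each window.

**Lemma 3.** *If instances with $|\Phi|=1$ take time $\tau$, then all instances take time $2^{O(r)}n^{O(\log n)}\tau$.*

*Proof.* Suppose $\Phi$ meets $s\ge2$ parts. The stabiliser of a set of $\lfloor s/2\rfloor$ of them has index at most $2^s$, and can be computed in time $2^{O(s)}n^{O(1)}$. By (R1) and (R2) we obtain at most $2^{s+1}$ instances whose windows meet at most $\lceil s/2\rceil$ parts. Iterating gives $2^{O(r)}$ instances, each with its window inside one part. In these, $H^\Phi$ is tame.

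If $H$ is intransitive on $\Phi$, apply (R2). Otherwise choose a system of $m\ge2$ blocks on which $H$ acts primitively. The kernel has index at most $m^b$, so we obtain at most $m^{b+1}$ instances with windows of size $|\Phi|/m$. By induction this recursion has at most $|\Phi|^{b+1}$ leaves. ∎

**Proposition 4.** *Let $C=H\sigma$ be an $r$-tame coset. In time $2^{O(r)}n^{O(\log n)}$ one can compute its intersection with any given coset. In the same time one can compute $C\cap\mathrm{Iso}(G,G')$ for any groups $G,G'$.*

Step 1 below is due to Luks [Lu], and Step 2 follows [KL, Wi]. Step 4 adapts Wiebking's recursion on pointwise stabilisers. Step 3 removes his requirement that windows be $G$-invariant.

*Proof.* **Step 1: intersections.** Let $E$ be a coset of pairs of bijections whose first coordinates form an $r$-tame coset. We find the pairs $(x,y)\in E$ with $x=y$.

For a window $\Phi$ invariant under the first coordinates, ask for the pairs that agree on $\Phi$. They form a coset, and (R1) and (R2) hold. If $\Phi=\{\alpha\}$, then $\alpha^x$ is constant on $E$. The condition then prescribes the image of one point under $y$, which takes polynomial time. Lemma 3 applies. Taking $E=C\times C'$ computes $C\cap C'$.

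**Step 2: one coset.** Suppose every $x\in C$ conjugates a group $K$ to $K'$. Given permutations $g,g'$, we find the $x\in C$ with $(Kg)^x=K'g'$.

Since $H$ normalises $K$, the set
$$E=\{(x,\;g^{-1}kxg'):x\in C,\ k\in K\}$$
is a coset of the group $\{(h,g^{-1}khg):h\in H,\ k\in K\}$. Moreover $(x,x)\in E$ if and only if $g^x\in K'g'$. Apply Step 1.

**Step 3: one point.** Suppose every $x\in C$ maps $\alpha$ to $\alpha'$ and conjugates $G_\alpha$ to $G'_{\alpha'}$. Put $G[\beta]=\{g\in G:\alpha^g=\beta\}$, and define $G'[\beta']$ similarly using $\alpha'$. For $x\in C$, we have $G^x=G'$ if and only if
$$G[\beta]^x=G'[\beta^x]\quad\text{for all }\beta\in\Omega.$$

Impose this condition only for $\beta$ in an invariant window $\Phi$. The solutions, if any, form a coset of $\{h\in H:G[\beta]^h=G[\beta^h]\text{ for all }\beta\in\Phi\}$, and (R1) and (R2) hold. If $\Phi=\{\beta\}$, then $\beta^x$ is constant. Each of the two sets is empty or a coset of the point stabiliser, so this case is trivial or is Step 2. Lemma 3 now computes $C\cap\mathrm{Iso}(G,G')$.

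**Step 4: the general case.** Consider the problem of computing $C\cap\mathrm{Iso}(G,G')$ with window $\Phi$, under the promise that every element of $C$ conjugates $G_{(\Phi)}$ to $G'_{(\Phi^\sigma)}$. The promise holds for $\Phi=\Omega$. Property (R1) is clear, and singleton windows are Step 3.

For (R2), let $\Phi=\Phi_1\sqcup\Phi_2$. Every solution conjugates $G_{(\Phi_1)}$ to $G'_{(\Phi_1^\sigma)}$. First find the subcoset of $C$ that does so. This is an instance with window $\Phi_2$, because $(G_{(\Phi_1)})_{(\Phi_2)}=G_{(\Phi)}$. On the resulting subcoset, the original problem satisfies the promise with window $\Phi_1$.

We have nested Lemma 3 three times, which gives the stated bound. ∎

## 4. Enumerating primitive overgroups

For $2\le m\le n$, we build a catalogue $\mathcal M_m$ of subgroups of $\mathrm{Sym}(m)$. It consists of $N(S)$ for the following groups $S$:

- one copy of each large group $A(k,j,\ell)$ of degree $m$;
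- each small group obtained from an action of $T^\ell$ on the cosets of a core-free subgroup of index $m$ generated by $4\ell$ elements.

The light simple groups of order at most $m^b$ can be written down from their standard generators. We try all $4\ell$-tuples in each $T^\ell$ of order at most $m^b$, and apply Lemma 2(d). This takes time $m^{O(\log^2n)}$. By (F2) and Lemma 2(a), the socle of every primitive group of degree $m$ is conjugate to one of these groups $S$.

A *frame* on a set $B$ of size $m$ consists of some $M=N(S)\in\mathcal M_m$ and a set of bijections $\lambda M$ from $B$ to $[m]$. The frame is small or large according as $S$ is. A group $U\le\mathrm{Sym}(B)$ preserves the frame exactly when $U^\lambda\le M$.

A large frame identifies $B$ with the $\ell$-tuples of $j$-subsets of $[k]$. Its *stars* are the $k\ell$ sets
$$\{w\in B:\ a\text{ belongs to the }i\text{th entry of }w^\lambda\},\qquad i\in[\ell],\ a\in[k].$$
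The $k$ stars with a given $i$ form a *cell*.

Two distinct stars meet in $mj^2/k^2$ points if they lie in different cells, and in fewer points otherwise. So the family of stars determines the cells. The bijections in the frame correspond exactly to the ways of numbering the cells and the stars within each cell. Thus we can test in polynomial time whether a family of sets comes from a large frame, and recover the frame.

**Lemma 5.** *Let $U\le\mathrm{Sym}(B)$ have $s$ orbits. The $U$-invariant frames can be listed in time $m^{O(s\log^2n)}$. For each large one, $U$ has at most $s\log m$ orbits on its stars.*

*Proof.* Treat each $M\in\mathcal M_m$ in turn.

*Small frames.* We claim that some $t=O(\log m)$ elements of $U$ generate a group with the same orbits as $U$. Suppose a subgroup has $s+e$ orbits. At least $e$ of them fill at most half of their $U$-orbit, and we choose a point in each of these. A uniformly random $u\in U$ moves each chosen point out of its orbit with probability at least $1/2$. So some $u$ moves at least $e/2$ of them out, and adjoining $u$ removes at least $e/4$ orbits. Iterating from the trivial group proves the claim.

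If $|U|>|M|$, there is no invariant frame with group $M$. Otherwise find such elements $u_1,\dots,u_t$ by exhaustive search. By (E), there are at most $|M|^tm^s$ candidates for $\lambda$, and we test each. Lemma 2(b) gives the time bound.

*Large frames.* Each point lies in $j\ell\le\log m$ stars. So $U$ has at most $s\log m$ orbits on incident point–star pairs, and hence on stars. Let $Z_1,\dots,Z_p$ represent the orbits on stars. Each $Z_i$ is a union of orbits of its stabiliser $U_{Z_i}$. These orbits correspond to the $U$-orbits on incident pairs, so there are at most $s\log m$ of them in total.

Since $2j\le k$, each star $Z$ contains points $w,w'$, possibly equal, that lie in no other common star. Hence $U_Z$ contains $U_w\cap U_{w'}$. The overgroups of this subgroup in $U$ correspond to the invariant equivalence relations on the orbit of $(w,w')$. By Lemma 1, we can therefore list $m^{O(\log m)}$ subgroups that include every possible $U_Z$.

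So the family of stars is specified by at most $s\log m$ subgroups from this list and at most $s\log m$ points, each assigned to one of the subgroups. We test all $m^{O(s\log^2m)}$ choices, discarding any that generates more than $m$ sets. ∎

## 5. Proofs of Theorems C and A

Alternating groups on different cells need not act independently. The next lemma describes their dependence. Its use of (F3) is in the spirit of Babai's analysis of giant representations [Ba].

Say that two linear orders on a set *nearly agree* if they are equal or differ by exchanging the first two elements. This relation passes to subsets. The alternating group can move any linear order to one that nearly agrees with any other.

**Lemma 6.** *Let $A\le\mathrm{Sym}(n)$ act on a set $\Gamma$, preserving a partition into at most $n$ cells, each of size greater than $d$. Suppose $A_\Theta$ induces at least $\mathrm{Alt}(\Theta)$ on every cell $\Theta$. Then there are an $A$-set $\Lambda$, an invariant partition of $\Lambda$ into "supercells", and an equivariant surjection $\pi:\Gamma\to\Lambda$ such that:*

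1. *$\pi$ maps each cell injectively into a supercell;*
2. *given two choices of linear orders on all the supercells, some element of $A$ carries the first choice to one that nearly agrees with the second on every supercell.*

*Proof.* Fix a chief series $1=N_0<\dots<N_t=A$. By Lemma 2(e), each simple factor $T$ of a non-tame chief factor is $\mathrm{Alt}(k)$ for some $k>d$. Let $\Lambda(T)$ be its natural domain, realised as the set of its subgroups of index $k$. The group $A$ acts by conjugation on the disjoint union of these sets. The subgroup $N_i$ acts trivially on the sets belonging to higher chief factors. On those belonging to $N_i/N_{i-1}$, it induces the full direct product of the alternating groups.

Fix a cell $\Theta$. Let $i$ be least such that $(N_i)_\Theta$ acts nontrivially on $\Theta$. Being normal in $A_\Theta$, this group induces at least $\mathrm{Alt}(\Theta)$. Its action factors through
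$$U=(N_i)_\Theta N_{i-1}/N_{i-1},$$
which has index at most $n$ in $N_i/N_{i-1}$. So this chief factor is not tame. Write it as $T_1\times\dots\times T_u$.

By (F3), $U\cap T_h$ contains $\mathrm{Alt}(D_h)$, where $D_h\subseteq\Lambda(T_h)$ is its largest orbit and omits at most $\log n$ points. Since $U$ normalises $U\cap T_h$, it preserves $D_h$. Thus each $\mathrm{Alt}(D_h)$ is normal in $U$. The quotient of $U$ by their product embeds in $\prod_h\mathrm{Sym}(\Lambda(T_h)\setminus D_h)$, which is tame.

It follows that some $\mathrm{Alt}(D_h)$ acts nontrivially on $\Theta$. Being simple and normal in $U$, it maps isomorphically onto $\mathrm{Alt}(\Theta)$. The index $h$ is unique, because different factors commute. As $|\Theta|>6$, this isomorphism is induced by a unique bijection $\Theta\to D_h$.

These bijections define $\pi$. The construction commutes with conjugation by $A$, so $\pi$ is equivariant. Its image $\Lambda$ is invariant, so it is a union of whole sets $\Lambda(T)$. Take these as the supercells. This proves 1.

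For 2, go through the chief factors from the top down. At $N_i/N_{i-1}$, use an element of $N_i$ to correct the orders on the supercells of that factor. This does not disturb the orders already corrected. ∎

### Schemes

Let $|\Omega|=n$. A *scheme* on $\Omega$ consists of the following data.

1. A sequence of rooted trees whose leaf sets partition $\Omega$. In each tree all leaves have the same depth. Nodes are identified with their sets of leaves.
2. A frame on the set of children of each inner node. Its group $M$, and hence the number $m\ge2$ of children, depends only on the tree and the depth. The list of these groups, by tree and depth, is the *type* of the scheme.
3. Two equivalence relations $\sim$ and $\approx$ on the set $\Gamma$ of all stars of all large frames, with $\sim$ refining $\approx$. Each cell must lie in one $\approx$-class and meet each $\sim$-class at most once.

The $\sim$-classes within one $\approx$-class form a *supercell*. Thus each cell is identified with a subset of a supercell. A frame has $k\ell\le m$ stars, so $|\Gamma|\le2n$ and there are at most $n$ cells.

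A scheme is *$G$-invariant* if $G$ preserves each tree, the family of frames, and both relations.

**Lemma 7.** *If $G\le\mathrm{Sym}(\Omega)$ has at most $r$ orbits, the $G$-invariant schemes can be listed in time $n^{O(r\log^2n)}$.*

*Proof.* There are at most $r^r$ choices for the sequence of leaf sets. The trees are then described by at most $\log n$ invariant partitions of $\Omega$, one for each depth. Lemma 1 gives $n^{O(r\log^2n)}$ choices.

Consider a tree whose leaves form $r'$ orbits. At a given depth, we choose one $G_v$-invariant frame for each representative $v$ of a $G$-orbit of nodes, and transport it by $G$. Let $s_v$ count the orbits of $G_v$ on the children of $v$. Then $\sum_vs_v$ counts the $G$-orbits at the next depth, so it is at most $r'$. By Lemma 5, this depth contributes $m^{O(r'\log^2n)}$ choices and at most $r'\log m$ orbits of stars.

The product of the numbers $m$ over the depths of a tree is at most $n$. So there are $n^{O(r\log^2n)}$ choices of frames in total, and $G$ has at most $r\log n$ orbits on $\Gamma$. Lemma 1 lists the choices of $\sim$ and $\approx$ within the stated time. ∎

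### Proof of Theorem C

*Construction.* List all $G$-invariant schemes and all $G'$-invariant schemes. For each, choose an arbitrary linear order on every supercell. This orders every cell. At each inner node $v$, choose a bijection $\lambda_v$ in its frame. If the frame is large, choose $\lambda_v$ to number the stars of each cell in increasing order.

Label each leaf by the number of its tree and the sequence of child numbers on the path to it. This is a bijection $\lambda$ from $\Omega$ to a set depending only on the type.

For a small frame put $M^*=M$. For a large frame put
$$M^*=\langle(1\,2)\rangle\wr\mathrm{Sym}(\ell)\le M.$$
For each type, let $W$ be the direct product, over the trees, of the iterated imprimitive wreath products of the groups $M^*$. By Lemma 2(b), $W$ is tame.

For every pair consisting of a $G$-invariant scheme and a $G'$-invariant scheme of the same type, output the coset $\lambda W\lambda'^{-1}$. Lemma 7 gives the time bound. A permutation $y$ carrying each tree of the first scheme to the corresponding tree of the second lies in this coset exactly when
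$$\lambda_v^{-1}\,y\,\lambda'_{v^y}\in M^*\quad\text{for every inner node }v.\tag{1}$$

*Correctness.* Suppose $X^x=Y$. Let $A\ge G$ be the stabiliser of $X$. We define an $A$-invariant scheme $\mathcal S$.

On each $A$-orbit, take the tree of a maximal chain of block systems. Then each $A_v$ acts primitively on the children of $v$. For one node at each depth, choose a frame $\lambda N(S)$ where $\lambda$ carries the socle of this primitive group to $S$. This frame is $A_v$-invariant, so we can transport it by $A$. The stabiliser of every cell induces at least the alternating group on it, so Lemma 6 applies. Let $\sim$ mean having the same image under $\pi$, and let $\approx$ mean having images in the same supercell.

The scheme $\mathcal S$ is $G$-invariant. Its image $\mathcal S^x$ is invariant under $A^x$, which is the stabiliser of $Y$ and so contains $G'$. Hence both schemes were listed, with some choices of orders $o$ and $o'$.

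By Lemma 6, some $a\in A$ carries $o$ to a choice that nearly agrees with the pullback of $o'$ along $x$. Put $y=ax$. Then $X^y=Y$ and $\mathcal S^y=\mathcal S^x$. Since $y$ carries frames to frames, the permutation in (1) lies in $M$. On each cell, $y$ preserves the order up to exchanging the first two stars. So that permutation lies in $M^*$, and $y$ belongs to a listed coset. ∎

### Proof of Theorem A

Let $\Omega=[N]\times\mathbb F_q$ and $n=Nq$. A vector $v$ acts on $\Omega$ by $(i,a)\mapsto(i,a+v_i)$. The two codes thus become permutation groups $V$ and $V'$. A monomial map acts by $(i,a)\mapsto(i^\rho,c_ia)$, and it conjugates the translation by $v$ to the translation by the image of $v$.

For monomial equivalence, let $L$ be the monomial group. For permutation equivalence, let $L$ be generated by the coordinate permutations and the scalar maps. Scalars preserve every linear code, so in both cases we seek an element of $L\cap\mathrm{Iso}(V,V')$.

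Adjoin the scalars to the given automorphism groups. This yields $G,G'\le L$ with at most $2r$ orbits on $\Omega$. Let $\mathrm{Sym}(\Omega)$ act on pairs consisting of a subgroup and a right coset of $L$, by $(U,Lz)^x=(U^x,Lzx)$. Then $G$ fixes $X=(V,L)$ and $G'$ fixes $Y=(V',L)$. The permutations mapping $X$ to $Y$ are exactly the elements sought.

Apply Theorem C. For each listed coset $C$, compute $(C\cap L)\cap\mathrm{Iso}(V,V')$ in time $n^{O(\log n)}$ by Proposition 4. The codes are equivalent if and only if one of these sets is nonempty. ∎

## 6. Proof of Theorem B

For permutation groups the primitive sections are known, so the frames need not be guessed. We first show that a transitive group contains all the non-tame composition factors of its normaliser. Related bounds appear in [GMP].

**Lemma 8.** *If $G\trianglelefteq A\le\mathrm{Sym}(\Delta)$, where $G$ is transitive and $|\Delta|\le n$, then $A/G$ is tame.*

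*Proof.* Use induction on $|\Delta|$, the case $|\Delta|=1$ being trivial. Let $\Sigma$ be a system of minimal non-singleton blocks for $A$, allowing $\Sigma=\{\Delta\}$. Let $K$ be the kernel of $A$ on $\Sigma$. By induction $A/GK$ is tame, so it remains to treat $K/(K\cap G)$.

For $B\in\Sigma$, let $S_B$ be the socle of the primitive group $A_B^B$. If these socles are small, then $K$ is tame by Lemma 2(b).

Suppose they are large. Let $K_0\trianglelefteq A$ consist of the elements of $K$ that act on every $B$ as an element of $S_B$. By Lemma 2(c), $K/K_0$ is tame, and each $K_0^B$ is trivial or equals $S_B$. So $K_0$ is trivial or a subdirect product of copies of $\mathrm{Alt}(k)$, and hence is a direct product of such copies.

Now $K_0\cap G$ is the product of some of these factors. The product $F$ of the others is normal in $A$ and meets $G$ trivially. So $F$ centralises the transitive group $G$, whence $|F|\le n<|\mathrm{Alt}(k)|$. Thus $F=1$ and $K_0\le G$. ∎

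Next we lift isomorphisms through one block system. Let $G\le\mathrm{Sym}(\Omega)$ have at most $r$ orbits, with $|\Omega|\le n$. Let $\Sigma$ be a system of minimal non-singleton blocks on one orbit $\Delta$. Bars denote actions on $\bar\Omega=(\Omega\setminus\Delta)\cup\Sigma$. We use primed notation for a second such group.

**Lemma 9.** *Let a coset $I\subseteq\mathrm{Iso}(\bar G,\bar G')$ be given, with $\bar GI=I$, whose elements map $\Sigma$ onto $\Sigma'$. Then*
$$J=\{x\in\mathrm{Iso}(G,G'):\ \Sigma^x=\Sigma',\ \bar x\in I\}$$
*can be computed in time $2^{O(r)}n^{O(\log n)}$.*

*Proof.* Assume $I=A\sigma$ is nonempty, so that $\bar G\trianglelefteq A$. We first apply the Frattini argument. Compute a Sylow 2-subgroup $R$ of $\bar G$. Multiply each generator of $A$ by an element of $\bar G$ so that it normalises $R$. The resulting elements generate a group $H$ with $A=\bar GH$.

The group $H$ is $r$-tame with respect to the orbits of $\bar G$. Indeed, for an orbit $O$, the group $H_O^O$ normalises both $\bar G^O$ and its Sylow 2-subgroup $R^O$. Its intersection with $\bar G^O$ lies in a Sylow 2-normaliser, so it is tame. The quotient by this intersection is tame by Lemma 8.

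Put $J_0=\{x\in J:\bar x\in H\sigma\}$, so that $J=GJ_0$. Let $K$ and $K'$ be the kernels of $G\to\bar G$ and $G'\to\bar G'$. If their orders differ, then $J$ is empty.

*Case 1: $K$ and $K'$ are trivial.* Fix $\omega\in B\in\Sigma$. For each $\omega'\in B'\in\Sigma'$, use Proposition 4 to find all $y\in H\sigma$ that map $B$ to $B'$ and conjugate $\overline{G_\omega}$ to $\overline{G'_{\omega'}}$.

Such a $y$ induces an isomorphism $\theta:G\to G'$ taking $G_\omega$ to $G'_{\omega'}$ and $G_B$ to $G'_{B'}$. Define $x$ to agree with $y$ outside $\Delta$ and to send $\omega^g$ to $(\omega')^{\theta(g)}$. Then $x$ induces $\theta$, and $\bar x=y$. Conversely, every $x\in J_0$ with $\omega^x=\omega'$ arises in this way. Lifting a representative and generators of each coset gives $J_0$, and hence $J$.

*Case 2: $K$ and $K'$ are nontrivial.* For $B\in\Sigma$, let $S_B$ be the socle of $G_B^B$. These socles are all permutation isomorphic. If they are not permutation isomorphic to the socles $S'_{B'}$, then $J$ is empty.

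Put $Q=1$ if the socles are small. If they are large, let $Q$ be a Sylow 2-subgroup of $K$. Put $Q_B=Q^B\cap S_B$, and make the same definitions for $G'$. In the large case $K^B\ge S_B$ by Lemma 2(c), so $Q_B$ is a Sylow 2-subgroup of $S_B$.

The group $L_B=N(S_B)\cap N(Q_B)$ is tame. In the small case this is Lemma 2(b). In the large case $L_B\cap S_B$ is a Sylow 2-normaliser, and the quotient by it is tame by Lemma 2(c). All the pairs $(S_B,Q_B)$ and $(S'_{B'},Q'_{B'})$ are permutation isomorphic, by Sylow's theorem. Lemma 2(d) and the Sylow algorithms compute isomorphisms between them, and also the groups $L_B$.

We can therefore construct the coset $C$ of all bijections $x$ such that $\Sigma^x=\Sigma'$, $\bar x\in H\sigma$, and $x$ carries each pair $(S_B,Q_B)$ to the pair on $B^x$. Its group is an extension of $\prod_BL_B$ by $H$, and is $r$-tame with respect to the orbits of $G$.

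Every $x\in J_0$ conjugates $K$ to $K'$. So for some $g\in K$, the element $gx$ conjugates $Q$ to $Q'$, and then $gx\in C$. Hence $J=G\,(C\cap\mathrm{Iso}(G,G'))$, which Proposition 4 computes. ∎

*Proof of Theorem B.* Call an invariant partition *admissible* if it refines the orbit partition and, on all orbits but at most one, is either discrete or a single class. By Lemma 1, $G'$ has at most $r2^rn^{O(\log n)}$ admissible partitions, and we can list them.

Fix a maximal chain $\Pi_0,\dots,\Pi_t$ of $G$-invariant partitions from the orbit partition to the discrete partition. Choose it to refine each orbit completely before starting the next. Then $t<n$, and each $\Pi_i$ is admissible.

For each $i$ and each admissible partition $\Pi'$ for $G'$, we compute the coset $I(i,\Pi')$ of those elements of $\mathrm{Iso}(G^{\Pi_i},G'^{\Pi'})$ that preserve the sizes of classes. For $i=0$, this coset is empty unless $\Pi'$ is the orbit partition. In that case it consists of all size-preserving bijections.

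Let $i>0$. The partition $\Pi_{i-1}$ is obtained by collapsing a system $\Sigma$ of minimal non-singleton blocks on one orbit of $G^{\Pi_i}$. An element $x\in I(i,\Pi')$ carries $\Sigma$ to such a system $\Sigma'$ for $G'^{\Pi'}$. Collapsing $\Sigma'$ gives a partition $\Pi''$. It is admissible, because $\Pi_{i-1}$ is admissible and $x$ preserves sizes. Moreover $\bar x\in I(i-1,\Pi'')$.

There are at most $n$ possible systems $\Sigma'$. For each one with $\Pi''$ admissible, apply Lemma 9 to the subcoset of $I(i-1,\Pi'')$ that maps the orbit $\Sigma$ to the orbit $\Sigma'$. Every resulting lift preserves sizes, since the classes in one orbit have equal size. So $I(i,\Pi')$ is the union of the resulting cosets.

This uses $2^{O(r)}n^{O(\log n)}$ applications of Lemma 9. For $i=t$ and $\Pi'$ discrete, we obtain $\mathrm{Iso}(G,G')$. ∎
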